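\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\numberwithin{equation}{section}

\newcommand{\Dcal}{\mathscr{D}}
\newcommand{\Ecal}{\mathscr{E}}
\newcommand{\Fcal}{\mathscr{F}}
\newcommand{\Pcal}{\mathscr{P}}
\newcommand{\Tcal}{\mathscr{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\DeclareMathOperator{\pol}{pol}

\begin{document}

\title{Diophantine sets over function fields via additive equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be an algebraic extension of $\mathbb F_p$. We give an elementary proof that $k[t]$ is Diophantine in $k(t)$, based on one additive equation used twice. The same equation shows that $k(t)$ is Diophantine in each of its finite separable extensions with constant field $k$. With Demeyer's theorem, it follows that listable sets are Diophantine over every global function field. Pasten and Vidaux obtained these results for $k=\mathbb F_q$ with $q\equiv 3\bmod 4$, by descent on elliptic curves.
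\end{abstract}

\maketitle


\section{Introduction}

By the theorem of Davis, Putnam, Robinson, and Matiyasevich \cite{DPR, Matiyasevich}, every listable subset of $\Z^n$ is Diophantine. A listable ring over which the listable and the Diophantine sets coincide is said to have the DPRM property \cite{PastenDPRM}. For global function fields, Hilbert's tenth problem was shown to be undecidable by Pheidas, Videla, Shlapentokh, and Eisentr\"ager \cite{Pheidas, Videla, Shlapentokh, Eisentraeger}, but the DPRM property remained open until the recent work of Pasten and Vidaux \cite{PV} and of Fehm \cite{Fehm}.

Throughout, $k$ is an algebraic extension of $\F_p$, finite or not, $F=k(t)$, and $K/F$ is a finite separable extension with constant field $k$. Diophantine definitions over a ring may use coefficients from that ring. The purpose of this note is to give short proofs of the next three theorems, which are the main results of \cite{PV} when $k=\F_q$ and $q\equiv 3\bmod 4$.

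\begin{theorem}\label{ThmA}
The ring $k[t]$ is a Diophantine subset of $F$.
\end{theorem}

\begin{theorem}\label{ThmB}
The field $F$ is a Diophantine subset of $K$.
\end{theorem}

As in \cite{PV}, a theorem of Demeyer \cite{Demeyer} turns these into a description of all Diophantine sets.

\begin{theorem}\label{ThmC}
If $k$ is finite, then a subset of $K^n$ is Diophantine if and only if it is listable.
\end{theorem}

The proofs in \cite{PV, Fehm} follow recent work over $\Q$ \cite{OpenAI, KPV}. They first build a Pheidas predicate, which restricts the orders of poles, using the finiteness of Tate--Shafarevich groups of isotrivial Jacobians. They then remove the remaining poles with a height bound and an interpretation of arithmetic. We use instead an additive equation that excludes poles outright, because its two sides would have poles of different orders. It has many polynomial solutions because it can rotate the digits of an exponent. The sum over a full rotation telescopes, and this produces the polynomials whose exponents avoid two digits. A second use of the equation adds two such exponents, and this produces all polynomials.

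Some comments on the inputs and on earlier work are in order.

\begin{itemize}

\item The proof of Theorem \ref{ThmA} is self-contained. Theorem \ref{ThmB} uses two published results: the Diophantine definability of $p$-power Frobenius orbits, and the Hasse--Weil bound. Both are also inputs of \cite{PV}, the second through Chebotarev's theorem. The DPRM theorem enters only in Theorem \ref{ThmC}, through \cite{Demeyer}.

\item The idea of recognizing $F$ inside $K$ by a height bound together with the congruence $x^Q\equiv x \bmod (t^Q-t)$ is due to Pasten and Vidaux. Here the height bound comes directly from the additive equation.

\item Theorem \ref{ThmA} for general $k$ is due to Fehm \cite{Fehm}, whose predicate is constructed in a companion paper, in five cases according to $p \bmod 12$. His work also gives Theorems \ref{ThmB} and \ref{ThmC} when $K$ is rational. The case $k=\overline{\F}_p$ was raised as a question in \cite{PV}.

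\item Pole estimates like Lemma \ref{LemmaPoles} are familiar from the study of wound unipotent groups \cite{Oesterle} and of additive polynomials \cite{CKP}. Reading the digits of exponents through the decomposition $\sum t^iz_i^r$ is the mechanism of Christol's theorem \cite{Christol}. Packing two exponents into one is Kronecker substitution, which also appears in \cite{Demeyer}. Telescoping along Frobenius powers goes back to \cite{Pheidas}.

\end{itemize}

Fehm proves more than Theorem \ref{ThmA}: he defines $k[u]$ uniformly in $u\in F$ by a formula without parameters. We do not recover this, and it would be interesting to know whether additive equations can do so.


\section{The additive predicate}\label{SecPredicate}

Fix a power $r\ge 5$ of $p$ and put $m=r-2$. For $T,x,y\in K$ consider the relation
\begin{equation}\label{EqnR}
R_T(x,y):\quad \exists\, z_0,\ldots,z_{m-1}\in K,\quad t^mx^r+\sum_{i=0}^{m-1}t^iz_i^r=T^my+\sum_{i=0}^{m-1}T^iz_i.
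\end{equation}
Let $\Tcal=\{t^{p^j}:j\ge 0\}$. We let $\Dcal$ be the set of those $x\in K$ for which there are $A,B,y\in K$ with
\begin{equation}\label{EqnD}
A,B\in\Tcal,\qquad R_A(y,y),\qquad R_B(x,y).
\end{equation}
For $N\ge 1$, we write $x\in\Dcal_N$ if $A$ and $B$ can be taken of degree at most $N$.

Let $C$ be the smooth projective curve over $\bar k$ with function field $\bar kK$. Let $S\subseteq \mathbb P^1(\bar k)$ be the finite set formed by $\infty$ and the branch points of $t:C\to\mathbb P^1$. A point $P\in C(\bar k)$ is called \emph{good} if $t(P)\notin S$. For finitely many elements $z_i\in K$ put $\pol_P(z_0,z_1,\ldots)=\max\{0,-v_P(z_0),-v_P(z_1),\ldots\}$.

\begin{lemma}[Poles]\label{LemmaPoles}
For each $P\in C(\bar k)$ there is a constant $c_P\ge0$, with $c_P=0$ if $P$ is good, such that for all $z_i,a_i,b\in K$ the equation
\begin{equation}\label{EqnAdditive}
\sum_{i=0}^m t^iz_i^r=b+\sum_{i=0}^m a_iz_i
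\end{equation}
implies $\pol_P(z_0,\ldots,z_m)\le \pol_P(a_0,\ldots,a_m,b)+c_P$.
\end{lemma}
\begin{proof}
Put $e=\pol_P(z_0,\ldots,z_m)$ and $h=\pol_P(a_0,\ldots,a_m,b)$. We may assume $e\ge1$. The right side of \eqref{EqnAdditive} has pole order at most $e+h$ at $P$.

Suppose that $P$ is good, so that $\pi=t-t(P)$ is a uniformizer. Write $z_i=\pi^{-e}(\gamma_i+O(\pi))$ with $\gamma_i\in\bar k$ not all zero. As $r$ is a power of $p$, the left side of \eqref{EqnAdditive} is
$$
\pi^{-re}\left(\sum_{i=0}^m\gamma_i^rt^i+O(\pi^r)\right).
$$
The sum is a nonzero polynomial in $t$ of degree at most $m$, so it vanishes at $P$ to order at most $m<r$. Hence $re-m\le e+h$, that is, $h\ge e+m(e-1)\ge e$.

Now let $P$ be one of the remaining points and let $L=\bar k((\pi))$ be the completion at $P$. Since $K/F$ is separable we have $dt\ne0$, so $t\notin L^p$ and $1,t,\ldots,t^m$ are linearly independent over $L^r=\bar k((\pi^r))$. All norms on a finite-dimensional vector space over the complete field $L^r$ are equivalent. Therefore the left side of \eqref{EqnAdditive} has pole order at least $re-c_P$, for some $c_P\ge0$ independent of the $z_i$. This gives $e\le(r-1)e\le h+c_P$.
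\end{proof}

In the opposite direction we have the next statement. It is a computation with monomials, carried out in Section \ref{SecDigits} independently of Sections \ref{SecField} and \ref{SecPoly}.

\begin{proposition}\label{PropDigits}
For each $x\in k[t]$ there are $A,B,y\in k[t]$ satisfying \eqref{EqnD}.
\end{proposition}

From now on, constants and $O$-terms in estimates depend only on $K$, $t$, and $r$.

\begin{theorem}[Properties of the additive predicate]\label{ThmD}
The following hold.
\begin{itemize}
\item[(D1)] $k[t]\subseteq\Dcal$.
\item[(D2)] Every $x\in\Dcal_N$ is regular at the good points, and has pole order $O(N)$ at the finitely many other points.
\end{itemize}
\end{theorem}
\begin{proof}
Item (D1) is Proposition \ref{PropDigits}. For (D2) we apply Lemma \ref{LemmaPoles} twice. For $R_A(y,y)$ take $z_m=y$, $a_i=A^i$, and $b=0$. For $R_B(x,y)$ take $z_m=x$, $a_i=B^i$ for $i<m$, $a_m=0$, and $b=B^my$. We obtain
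$$
\pol_P(y)\le mN\pol_P(t)+c_P\quad\mbox{and}\quad \pol_P(x)\le 2mN\pol_P(t)+2c_P.
$$
At a good point both $\pol_P(t)$ and $c_P$ are zero.
\end{proof}


\section{Defining the rational subfield}\label{SecField}

In this section $Q$ ranges over the powers $1,p,p^2,\ldots$ of $p$.

\begin{lemma}[Frobenius powers]\label{LemmaFrob}
The sets $\Pcal=\{(x,x^Q)\}$ and $\Fcal=\{(x,x^Q,t^Q)\}$, with $x\in K$ and $Q$ varying, are Diophantine over $K$. In particular, so are $\Tcal$ and $\Dcal$.
\end{lemma}
\begin{proof}
The set $\Pcal$ is Diophantine over every function field of characteristic $p$, by Eisentr\"ager and Shlapentokh \cite[Section 5]{ES}; see also \cite[Corollary 4.5]{Daans}.

The passage to $\Fcal$ is a standard device. If $(x,w,T)\in\Fcal$, then the four pairs
$$
(t,T),\quad (x,w),\quad (tx,Tw),\quad ((t+1)x,(T+1)w)
$$
lie in $\Pcal$. Conversely, suppose that they do, with exponents $Q,Q_0,Q_1,Q_2$ respectively. We must show $w=x^Q$, and we may assume $x\ne0$. Then $x^{Q_0-Q_1}=t^{Q_1-Q}$ and $x^{Q_0-Q_2}=(t+1)^{Q_2-Q}$. Since $t$ and $t+1$ are multiplicatively independent, eliminating $x$ gives $(Q_1-Q)(Q_0-Q_2)=0$. If $Q_1=Q$, the third pair gives $w=x^Q$. If $Q_0=Q_2$, then $(t+1)^{Q_2-Q}=1$, so $Q_0=Q$.
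\end{proof}

We use the Hasse--Weil bound \cite[Theorem 5.2.3]{Stichtenoth} in the following form: an absolutely irreducible curve over $\F_Q$ of geometric genus at most $g$ has at most $Q+1+2g\sqrt Q$ nonsingular $\F_Q$-points.

\begin{lemma}[Point count]\label{LemmaCount}
There is a constant $\kappa$ with the following property. If $x\in\Dcal_N$, $Q\ge\kappa N$, and $x^Q-x\in(t^Q-t)\Dcal$, then $x\in F$.
\end{lemma}
\begin{proof}
Let $f(t,X)=\sum_i f_i(t)X^i$ be the monic minimal polynomial of $x$ over $F$, of degree $d$ and with discriminant $\Delta(t)\ne0$. It stays irreducible over $\bar k(t)$, since $k$ is the constant field of $K$. Thus the curve $f=0$ is absolutely irreducible. It is dominated by $C$ through $(t,x)$, so its geometric genus is at most the genus $g$ of $C$.

The $f_i$ and $\Delta$ are polynomials of bounded degree in the conjugates of $x$. By (D2), they are rational functions of $t$ of degree $O(N)$ with all their poles in $S$. Hence the set
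$$
Z=\{\alpha\in\F_Q\setminus S:\Delta(\alpha)\ne0\}
$$
has at least $Q-O(N)$ elements. For $\alpha\in Z$ the polynomial $f(\alpha,X)$ has $d$ distinct roots, each of the form $x(P)$ for a point $P$ with $t(P)=\alpha$. Such a point is good and is a zero of $t^Q-t$, so the hypothesis and (D2) give $x(P)^Q=x(P)$. Thus all $d$ roots lie in $\F_Q$.

In particular $f_i(Z)\subseteq\F_Q$. So $f_i$ agrees on $Z$ with the rational function obtained by raising its coefficients to the power $Q$. Both have degree $O(N)$, so they are equal if $\kappa$ is large. The curve $f=0$ is then defined over $\F_Q$, and we have found $d|Z|$ nonsingular $\F_Q$-points on it. Therefore
$$
d\,(Q-O(N))\le Q+1+2g\sqrt Q,
$$
which forces $d=1$ if $\kappa$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmB}]
Enlarge $\kappa$ to a power of $p$. Let $\Ecal$ be the set of $x\in K$ for which there are $A,B,y,w,T\in K$ satisfying \eqref{EqnD} and
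$$
(A^\kappa,T),\,(B^\kappa,T)\in\Pcal,\qquad (x,w,T)\in\Fcal,\qquad w-x\in(T-t)\Dcal.
$$
By Lemma \ref{LemmaFrob} this set is Diophantine. The conditions involving $\Pcal$ and $\Fcal$ say that $T=t^Q$ and $w=x^Q$ for some $Q\ge\kappa\max\{\deg A,\deg B\}$. So $\Ecal\subseteq F$ by Lemma \ref{LemmaCount}.

Given $x\in k[t]$, take $A,B,y$ from Proposition \ref{PropDigits}, and take $Q\ge\kappa\max\{\deg A,\deg B\}$ with $x\in\F_Q[t]$. Then $x^Q-x=x(t^Q)-x(t)$ is divisible by $t^Q-t$ in $k[t]$, so $x\in\Ecal$ by (D1). Hence $k[t]\subseteq\Ecal\subseteq F$, and $F$ is the Diophantine set of quotients $u/v$ with $u,v\in\Ecal$ and $v\neq0$.
\end{proof}


\section{Defining the polynomial ring}\label{SecPoly}

For Theorem \ref{ThmA}, all that we need from Lemma \ref{LemmaFrob} is that $\Tcal$ is Diophantine over $F$. This follows from a version of a lemma of Pheidas \cite{Pheidas}. We include its proof only so that Theorem \ref{ThmA} rests on no citation.

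\begin{lemma}[Pheidas]\label{LemmaPheidas}
Let $G$ be the additive group $\{u^r-u:u\in F\}$. An element $T\in F^\times$ has the form $t^{r^n}$ with $n\ge0$ if and only if both $T-t$ and $T^{-1}-t^{-1}$ lie in $G$.
\end{lemma}
\begin{proof}
The two conditions hold for $T=t$, and they hold for $T^r$ if and only if they hold for $T$. All poles of elements of $G$ have order divisible by $r$, so the conditions fail for constant $T$. It therefore suffices to show that they force $T=t$ when $T\notin F^r$.

Away from $0$ and $\infty$, the order of $T$ is divisible by $r$: use the first condition at poles and the second at zeros. As $k$ is perfect and $T\notin F^r$, the orders at $0$ and $\infty$ are then not divisible by $r$. So $T$ has a zero at $0$ by the first condition, and this zero is simple by the second. Symmetrically, $T$ has a simple pole at $\infty$. Thus $T=ts^r$ with $s\in F$ regular at $\infty$. The first condition now reads $u^r+t(1-s)^r=u$ for some $u\in F$. By Lemma \ref{LemmaPoles} with $K=F$, the function $s$ has no finite poles, so it is constant. Finally, $T-t=(s^r-1)t$ cannot have a simple pole, so $T=t$.
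\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmA}]
Take $K=F$. The set $\Tcal$ is the union of the images of $\{t^{r^n}:n\ge0\}$ under the finitely many maps $T\mapsto T^{p^i}$ with $p^i<r$. By Lemma \ref{LemmaPheidas} it is Diophantine, and hence so is $\Dcal$. Here $S=\{\infty\}$, so Theorem \ref{ThmD} gives $\Dcal=k[t]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmC}]
Diophantine sets are listable. For the converse we use Demeyer's theorem \cite{Demeyer}: for finite $k$, every listable subset of a cartesian power of $k[t]$ is Diophantine over $k[t]$. By Theorems \ref{ThmA} and \ref{ThmB}, such a set is also Diophantine over $K$. Fix a basis $(\omega_j)$ of $K/F$ and let $X\subseteq K^n$ be listable. The tuples $(a_{ij},b)$ of polynomials with $b\ne0$ and $(b^{-1}\sum_ja_{ij}\omega_j)_{i=1}^n\in X$ form a listable set, which is therefore Diophantine over $K$. So is its image $X$.
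\end{proof}


\section{The digits argument}\label{SecDigits}

It remains to prove Proposition \ref{PropDigits}. For $T\in K$ let $W_T$ be the additive group of all sums $\sum_{i<m}(t^iz_i^r-T^iz_i)$ with $z_i\in K$. Then
\begin{equation}\label{EqnRule}
t^iz^r\equiv T^iz \pmod{W_T}\qquad\mbox{for } z\in K\mbox{ and }0\le i<m,
\end{equation}
and $R_T(x,y)$ says that $t^mx^r\equiv T^my \pmod{W_T}$. In particular, for fixed $T$ the pairs satisfying $R_T$ form an additive group.

Call an integer $a\ge0$ \emph{admissible} if all of its digits in base $r$ are smaller than $m$.

\subsection{Moving digits.}
Applied to a monomial, with $T=t^{r^n}$, the rule \eqref{EqnRule} removes the lowest digit of the exponent, shifts the other digits down, and adds the removed digit at position $n$. The next lemma records the effect of $n$ such steps.

\begin{lemma}[Rotation]\label{LemmaRotation}
Let $T=t^{r^n}$ and let $a<r^n$ be admissible. Then $R_T(t^aw,\,t^aw^{r^{n+1}})$ holds for every $w\in K$.
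\end{lemma}
\begin{proof}
Put $u=t^mw^r$. For $0\le j\le n$ write $a=\ell_j+r^jh_j$ with $0\le\ell_j<r^j$, and set
$$
M_j=t^{h_j}\,(t^{r\ell_j}u)^{r^{n-j}}.
$$
For $j<n$, let $i<m$ be the digit of $a$ at position $j$, so that $h_j=i+rh_{j+1}$ and $\ell_{j+1}=\ell_j+ir^j$. With $z=t^{h_{j+1}}(t^{r\ell_j}u)^{r^{n-j-1}}$ we have $M_j=t^iz^r$ and $M_{j+1}=T^iz$. Hence \eqref{EqnRule} gives
$$
T^m\,t^aw^{r^{n+1}}=M_0\equiv M_1\equiv\cdots\equiv M_n=t^m(t^aw)^r\pmod{W_T},
$$
as required.
\end{proof}

\subsection{The choice of witnesses.}
Let $x=\sum_e\gamma_et^e\in k[t]$. Its coefficients lie in a finite field, so we can choose $n$ with $r^n>\deg x$ and $\gamma_e^{r^{n+1}}=\gamma_e$ for all $e$. Since $r\ge5$, we have $r-1\le2(m-1)$, so every digit is a sum of two digits smaller than $m$. Splitting digit by digit, write each $e<r^n$ as $e=a_e+b_e$ with $a_e,b_e<r^n$ admissible. The integer
$$
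e^*=a_e+r^{n+1}b_e
$$
is admissible and smaller than $r^{2n+1}$, because the digits of $a_e$ and $b_e$ now occupy disjoint positions. Put
$$
A=t^{r^{2n+1}},\qquad B=t^{r^n},\qquad y=\sum_e\gamma_et^{e^*}.
$$
We apply Lemma \ref{LemmaRotation} twice for each $e$.
\begin{itemize}
\item With $T=A$, $a=e^*$, and $w=\gamma_e$, it gives $R_A(\gamma_et^{e^*},\gamma_et^{e^*})$, since $\gamma_e^{r^{2n+2}}=\gamma_e$.
\item With $T=B$, $a=a_e$, and $w=\gamma_et^{b_e}$, it gives $R_B(\gamma_et^e,\gamma_et^{e^*})$, since $\gamma_e^{r^{n+1}}=\gamma_e$.
\end{itemize}
Summing over $e$ yields $R_A(y,y)$ and $R_B(x,y)$. This proves Proposition \ref{PropDigits}. \qed

\subsection{An example.}
Let $p=r=5$ and $x=t^4$. With $n=1$ and $4=2+2$ we get $A=t^{125}$, $B=t^5$, and $y=t^{52}$. For $R_A(y,y)$ take $(z_0,z_1,z_2)=(t^{67},0,t^{13}+t^{85})$; both sides of \eqref{EqnR} equal $t^{67}+t^{263}+t^{335}+t^{427}$. For $R_B(x,y)$ take $(z_0,z_1,z_2)=(0,0,t^{13})$; both sides equal $t^{23}+t^{67}$.


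\section{Acknowledgements and use of AI}

The formulation of the three theorems and the strategy of Section \ref{SecField} are owed to Pasten and Vidaux \cite{PV}. This note was written by an AI model, and it has not been refereed or formally verified.


\end{document}
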